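\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{defn}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\F}{\mathcal{F}}

\title{Thin convex sets cannot cover a symmetric body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If closed convex sets with inradii $r_1,r_2,\ldots$ cover the unit ball of a
finite-dimensional or reflexive normed space, then
$\sum_i r_i \log^9(2/r_i)$ is at least an absolute constant.
Up to a polylogarithmic factor, this extends Kadets's theorem
from the Euclidean norm to all norms, and Ball's theorem
from planks to all convex sets.
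It follows that among $n$ convex sets covering the ball, one has inradius
$\Omega(1/(n \log^9 n))$, and that the critical exponent
for covering a reflexive space by convex sets is one.
\end{abstract}

\maketitle

\section{Introduction}

A centrally symmetric convex body $K \subset \R^d$ is the unit ball of a norm,
and the norm tells us which convex sets are thin.
The inradius $r(C)$ of a convex set $C$ is the supremum of the numbers $r$
such that $C$ contains a translate of $rK$.
The simplest thin sets are planks.
The inradius of a plank is its width divided by the width of $K$
in the same direction.

This paper is about the following problem.
{\em If convex sets cover $K$, how small can the sum of their inradii be?}

Parallel planks show that the sum can be one,
and it is conjectured that it is never smaller.
The conjecture would unite two theorems that grew out of Bang's solution
of the plank problem~\cite{Bang}.
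Ball proved it for planks and every norm~\cite{Ball}
(see~\cite{AP} for a short proof).
Kadets proved it for all convex sets and the Euclidean norm~\cite{Kadets}
(see~\cite{Ohmann,ABezdek} for the Euclidean plane,
and~\cite{Balitskiy} for a generalization).
The surveys~\cite{KBezdek,Verreault} describe this circle of problems.

When neither the norm nor the sets are special, much less is known.
Akopyan and Karasev proved the conjectured bound for convex partitions in the plane,
and for a class of partitions in higher dimensions~\cite{AK}.
Ambrus proved it under additional assumptions on the sets~\cite{Ambrus}.
For arbitrary coverings, the best lower bound we know of in the literature is $1/\sqrt{d}$.
It comes from applying Kadets's theorem to the John ellipsoid of $K$.

One may hope to enclose each set in a narrow plank and then quote Ball.
This fails badly in high dimensions.
Consider the hyperplane $x_1+\cdots+x_d=0$ with the $\ell_1$ norm.
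The simplex $\{x : \max_j x_j \leq \tfrac{1}{2d}\}$ in this hyperplane
has inradius $\tfrac1d$,
yet in every direction it is half as wide as the unit ball.

We obtain a bound that depends neither on the dimension nor on the number of sets.
We state it for real reflexive Banach spaces (of positive dimension),
which include all finite-dimensional normed spaces.
Here $\log$ is in base two, and a term with $r_i=0$ is read as zero.

\begin{theorem*}
There is an absolute constant $c>0$ with the following property.
Let $K$ be the closed unit ball of a reflexive Banach space.
If finitely or countably many closed convex sets $C_i \subseteq K$
with inradii $r_i$ cover $K$, then
$$\sum_i r_i \log^9 (2/r_i) \geq c .$$
\end{theorem*}

The theorem answers the question up to a polylogarithmic factor.
It does not prove the conjectured value one,
and we do not know how to remove the logarithms.
The proof also relies on the symmetry of $K$.
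For non-symmetric bodies even the case of planks is open; see~\cite{BY}.

\subsection{Applications}
The first consequence concerns finite coverings.
Cutting $K$ into $n$ equal parallel planks gives inradii $1/n$.
In no norm and in no dimension can convex sets do much better.

\begin{corollary*}
If $n \geq 2$ convex sets cover a centrally symmetric convex body,
then their inradii sum to $\Omega(1/\log^9 n)$.
In particular, one of them has inradius $\Omega(1/(n \log^9 n))$.
\end{corollary*}

\begin{proof}
Taking closures and intersecting with the body does not increase the inradii.
There is a constant $B \geq 1$ such that $r \log^9(2/r) \leq B \sqrt{r}$ on $[0,1]$.
The sets with $r_i \leq (c/2Bn)^2$ therefore contribute at most $c/2$
to the sum in the theorem.
All other sets have $\log(2/r_i) = O(\log n)$.
\end{proof}

The second consequence concerns coverings of the whole space.
Parallel planks with inradii $1,\tfrac12,\tfrac13,\ldots$ can cover any normed space,
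so $\sum_i r_i^p$ can be finite for every $p>1$.
The exponent one is critical.

\begin{corollary*}
If countably many closed convex sets with inradii $r_i$ cover a reflexive Banach space,
then $\sum_i r_i^p = \infty$ for every $0<p<1$.
\end{corollary*}

\begin{proof}
There is a constant $B_p$ such that $r \log^9(2/r) \leq B_p r^p$ on $[0,1]$.
Shrink the sets by a factor $R$ and intersect them with $K$.
The theorem gives $\sum_i r_i^p \geq c R^p/B_p$, for every $R>0$.
\end{proof}

\subsection{Outline}
We search for an uncovered point by a repair procedure,
in the spirit of Moser and Tardos~\cite{MT}.
Start at the center of $K$.
As long as the current point lies in some $C_i$,
give it a random push of length roughly $r_i$.
The total length of the pushes bounds the norm of the point,
so we need to show that an average set calls for few pushes.

In which direction should we push?
Duality supplies candidates.
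A {\em witness} is an affine function $\ell$ whose linear part $\ell'$ has norm one.
For each witness, fix a vector $v_\ell \in K$ with $\ell'(v_\ell)=1$;
it exists by reflexivity.

\begin{lemma}
\label{lem:witness}
Let $C \subseteq K$ be non-empty, closed and convex, and let $r > r(C)$.
There is a finitely supported distribution $\nu$ on witnesses
such that every witness in its support is negative on $C$, and
$$\E_{\ell \sim \nu} \ell(x) \geq -r \qquad \text{for all } x \in K.$$
\end{lemma}

This standard fact is proved in Section~\ref{sec:witness}.
At a point of $C$, most witnesses are within $O(r)$ of zero.
Making just one of them positive takes the point out of $C$.

Why should the pushes not undo each other forever?
Our answer loosely resembles an argument in the work of Yehuda and Yehudayoff
on slicing the hypercube~\cite{YY}.
They remove heavy columns from a matrix one at a time, and charge the removals to the rows.
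A row that keeps being charged accumulates {\em scales},
and anti-concentration makes a row with many scales harmless.
So each row is charged only a few times.
We also count scales, with the distance to a hyperplane in the role of the scale.

For this to work in every norm, the pushes should be Cauchy variables.
Throughout, $\xi$ denotes a random variable with density $\tfrac{1}{\pi(1+u^2)}$.

\begin{defn}
A Cauchy walk is a sequence $Y_0,\ldots,Y_T$ of real random variables
adapted to a filtration $\F_0,\ldots,\F_T$, with $Y_0$ constant,
together with bounded sizes $\gamma_1,\ldots,\gamma_T \geq 0$.
Each $\gamma_s$ is $\F_{s-1}$-measurable, and conditioned on $\F_{s-1}$
the increment $Y_s-Y_{s-1}$ is distributed as $\gamma_s \xi$.
\end{defn}

There are about $\log(1/h)$ scales between $h$ and one.
The next lemma says that this is how many times a Cauchy walk
can be disturbed while it is $h$-close to zero,
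however the sizes are chosen (Section~\ref{sec:scales}).

\begin{lemma}
\label{lem:scales}
Consider a Cauchy walk with $\gamma_1+\cdots+\gamma_T \leq 1$.
Let $h>0$, and let $0 \leq \sigma_1 \leq \sigma_2 \leq \cdots \leq T$ be stopping times.
Then
$$\E \sum_k 1_{|Y_{\sigma_k}| \leq h} \cdot
\min \Big\{ 1, \frac1h \sum_{\sigma_k < s \leq \sigma_{k+1}} \gamma_s \Big\}
\leq 9 \ln (1+1/h).$$
\end{lemma}

For planks, this would be enough.
For general sets, it controls only {\em typical} witnesses.
The point may be kept outside $C_i$ by the few witnesses that we pushed,
and later pushes might attack precisely those.

Two more facts deal with this danger.
The first is that attacks are expensive (Section~\ref{sec:positive}).

\begin{lemma}
\label{lem:positive}
Consider a Cauchy walk with $Y_0 \geq 1$, and let $L \geq 1$.
With probability at least $\tfrac{1}{124 \sqrt{L}}$,
we have $Y_s>0$ for every $s$ such that $\gamma_1+\cdots+\gamma_s \leq L$.
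\end{lemma}

The second is that attacks cannot be aimed well.
A run of the procedure can be summarized by a short list,
with one item for every $L$ units of pushing.
A short list can single out only few of the random witnesses
(Section~\ref{sec:compress}).
The gap between $1/\sqrt{L}$ and $1/L$ is what closes the argument
(Section~\ref{sec:main}).

\section{Witnesses}
\label{sec:witness}

\begin{proof}[Proof of Lemma~\ref{lem:witness}]
Let $x \in K$.
Because $r>r(C)$, some point $y \in x+rK$ is not in $C$.
Strictly separate $y$ from $C$.
This gives a witness $\ell$ that is negative on $C$ and positive at $y$,
and hence $\ell(x) > -r$.

The sets $\{\ell > -r\}$ are weakly open and $K$ is weakly compact.
So there are witnesses $\ell_1,\ldots,\ell_M$, all negative on $C$,
such that $\max_k \ell_k > -r$ on $K$.
The image of $K$ under $(\ell_1,\ldots,\ell_M)$ is a convex set
that misses the orthant $(-\infty,-r]^M$.
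A hyperplane separating the two has a non-negative normal vector.
Normalize it to a probability vector $\nu$.
\end{proof}

\section{Counting scales}
\label{sec:scales}

The Cauchy density is the Poisson kernel of the upper half-plane.
The Poisson formula for harmonic functions of sublinear growth thus reads
\begin{align}
\label{eqn:poisson}
\E F(y+\gamma \xi, h) = F(y,h+\gamma).
\end{align}
We use it for the functions
$$\ln \sqrt{y^2+h^2}, \qquad \frac{h}{y^2+h^2}, \qquad \arctan \frac{y}{h}$$
with $h>0$, and for the real part of the complex square root,
$$\sqrt{\tfrac12 \big(y+\sqrt{y^2+h^2}\big)},$$
with $h=0$.
The first of these functions counts scales.
It is a smoothed form of the potential behind
the polynomial method for plank problems (see e.g.~\cite{GKP}).

\begin{proof}[Proof of Lemma~\ref{lem:scales}]
Write
$$U(y) = \ln \sqrt{y^2+h^2}, \qquad P(y) = \frac{h^2}{y^2+h^2},
\qquad \theta_s = \frac{\gamma_s}{h+\gamma_s}.$$
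Condition on $\F_{s-1}$, and let $y = Y_{s-1}$.
By~\eqref{eqn:poisson} and the concavity of the logarithm,
\begin{align*}
\E U(Y_s) - U(y)
& = \tfrac12 \ln \big( 1-P(y) + P(y) (1+\gamma_s/h)^2 \big) \\
& \geq P(y) \ln (1+\gamma_s/h) \geq \theta_s P(y).
\end{align*}
Let $h_s = h+1-\gamma_1-\cdots-\gamma_s \geq h$.
By~\eqref{eqn:poisson}, the sequence $\ln \sqrt{Y_s^2+h_s^2}$ is a martingale.
Hence
$$\E U(Y_T) \leq \ln \sqrt{Y_0^2+(h+1)^2} \leq U(Y_0) + \ln(1+1/h).$$
The two estimates together give
\begin{align}
\label{eqn:total}
\E \sum_{s=1}^T \theta_s P(Y_{s-1}) \leq \ln(1+1/h).
\end{align}

Now fix $k$, condition on $\F_{\sigma_k}$,
and suppose that $z = Y_{\sigma_k}$ satisfies $|z| \leq h$.
For $s \geq \sigma_k$, let
$$f_s = \min \Big\{ 1, \frac1h \sum_{\sigma_k < u \leq s} \gamma_u \Big\}
\qquad \text{and} \qquad G_s = (1-f_s) P(Y_s-z).$$
For $s>\sigma_k$, the value of $f_s$ is known at time $s-1$,
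and $f_s - f_{s-1} \leq \min\{1,\gamma_s/h\} \leq 2\theta_s$.
By~\eqref{eqn:poisson}, for every $y$,
$$\E_\xi P(y+\gamma_s \xi) = \frac{h(h+\gamma_s)}{y^2+(h+\gamma_s)^2}
\geq (1-\theta_s) P(y).$$
Therefore
\begin{align*}
\E[G_s \mid \F_{s-1}]
& \geq G_{s-1} - 3 \theta_s P(Y_{s-1}-z)
\geq G_{s-1} - 9 \theta_s P(Y_{s-1}),
\end{align*}
where the last step uses $y^2+h^2 \leq 3((y-z)^2+h^2)$.
We have $G_{\sigma_k}=1$ and $f_s \leq 1-G_s$.
By optional stopping, under our conditioning,
$$\E f_{\sigma_{k+1}} \leq 9 \E \sum_{\sigma_k < s \leq \sigma_{k+1}} \theta_s P(Y_{s-1}).$$
Sum over $k$ and apply~\eqref{eqn:total}.
\end{proof}

\section{Staying positive}
\label{sec:positive}

For sums of independent and identically distributed Cauchy variables,
the exponent $1/2$ in Lemma~\ref{lem:positive} is classical (see~\cite{Darling}).
Our sizes are chosen adaptively, so we include a proof.

\begin{proof}[Proof of Lemma~\ref{lem:positive}]
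Freeze the walk just before the sum of the sizes would exceed $L$.
The result is again a Cauchy walk.
We may thus assume that $\gamma_1+\cdots+\gamma_T \leq L$,
and we need to bound the probability that the walk is always positive.
Let $\tau$ be the first time that $Y_s \notin (0,L)$,
and let $\tau = T$ if there is no such time.

We first show that
\begin{align}
\label{eqn:reach}
\Pr[Y_\tau > 0] \geq \frac{1}{31 \sqrt{L}}.
\end{align}
This is clear if $Y_0 \geq L$, so let $Y_0<L$.
Write $y_+ = \max\{y,0\}$.
By~\eqref{eqn:poisson}, the sequence $\sqrt{(Y_s)_+}$ is a submartingale.
In particular, $\E \sqrt{(Y_\tau)_+} \geq 1$.

To control the overshoot, let $0<y<L$ and $0<\gamma \leq L$, and put $Y = y+\gamma \xi$.
The density of $Y$ is at least $\frac{\gamma}{5 \pi L^2}$ on $[L,2L]$,
and at most $\frac{4\gamma}{\pi u^2}$ at every $u \geq 2L$.
Consequently,
$$\E \big[ \sqrt{Y_+} \, 1_{Y \geq 2L} \big]
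\leq \frac{8 \gamma}{\pi \sqrt{2L}} \leq 29 \sqrt{L} \, \Pr[Y \geq L].$$
Applying this to each step up to time $\tau$, we get
$$1 \leq \E \sqrt{(Y_\tau)_+}
\leq \sqrt{2L} \, \Pr[Y_\tau>0] + 29 \sqrt{L} \, \Pr[Y_\tau \geq L],$$
and~\eqref{eqn:reach} follows.

If $0<Y_\tau<L$, then $\tau=T$ and the walk was always positive.
Next, condition on $\F_\tau$ and suppose that $Y_\tau \geq L$.
By~\eqref{eqn:poisson}, the sequence
$$M_s = \arctan \frac{Y_s}{2L-\gamma_1-\cdots-\gamma_s}$$
is a martingale.
It is at least $\arctan \tfrac12$ at time $\tau$, it never exceeds $\tfrac{\pi}{2}$,
and it has the sign of $Y_s$.
Stop it when it first becomes non-positive.
The probability that this never happens is at least
$\tfrac{2}{\pi} \arctan \tfrac12 > \tfrac14$.
\end{proof}

\section{Compression}
\label{sec:compress}

A function with a short description cannot be much larger on a random sample
than it is on average.
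This principle underlies sample compression in learning theory (see~\cite{FW}).
We need a version for many samples at once.

A {\em table} is a finite collection of independent, finitely supported random witnesses.
The witness in cell $u$ is denoted by $\ell_u$, and we write $v_u = v_{\ell_u}$.
Every cell has a positive integer {\em level},
and at most $4^j$ cells have level $j$.
The cells are partitioned into {\em batches}.
All cells of a batch $b$ have the same level and the same distribution $\nu_b$.

\begin{defn}
A record for level $j$ consists of a sequence $g = (g_1,\ldots,g_q)$ of cells,
a set $S$ of batches of level $j$,
and a possibly empty interval $I_b \subseteq \{1,\ldots,q\}$ for each $b \in S$.
The sequence may be empty and may have repetitions.
Its length $|g|$ is the sum of the levels of $g_1,\ldots,g_q$.
\end{defn}

Given the contents of the table, a record defines for each $b \in S$ the function
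$$\psi_b(\ell) = \min \Big\{ 1, \sum_{p \in I_b} |\ell'(v_{g_p})| \Big\}.$$

\begin{lemma}
\label{lem:compress}
For every $j$, there is a function $Z \geq 0$ of the table with $\E Z \leq 2$
such that all records for level $j$ satisfy
$$\sum_{b \in S} \sum_{u \in b} \psi_b(\ell_u)
\leq 2 \sum_{b \in S} |b| \E_{\ell \sim \nu_b} \psi_b(\ell) + 5|g| + 3j|S| + Z.$$
\end{lemma}

\begin{proof}
Fix a record, and let
$$X = \sum_{b \in S} \sum_{u \in b}
\Big( \psi_b(\ell_u) - 2 \E_{\ell \sim \nu_b} \psi_b(\ell) \Big).$$
Reveal the cells that occur in $g$.
This determines all the functions $\psi_b$, and these cells contribute at most $q$ to $X$.
The other cells are still independent.
Each of them contributes a factor of at most one to $\E e^X$,
because $e^w \leq 1+2w$ for $w \in [0,1]$.
So $\E e^X \leq e^q$.

Let $Z$ be the supremum of $X - 5|g| - 3j|S|$ over the countably many records.
The empty record shows that $Z \geq 0$.
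There are at most $4^j$ batches of level $j$,
and at most $(q+1)^2$ intervals for each.
For a fixed $g$, the sum of $e^{-3j|S|}$
over all choices of $S$ and of the intervals is thus at most
$$\big( 1 + (q+1)^2 16^{-j} \big)^{4^j} \leq e^{q+1},$$
using $e^3 \geq 16$, and $1+w^2 \leq e^w$ for $w \geq 0$.
Since $q \leq |g|$,
$$\E e^Z \leq \sum_g e^{2q+1-5|g|}
\leq e \sum_{q \geq 0} \Big( \sum_{k \geq 1} 4^k e^{-3k} \Big)^q
\leq e \sum_{q \geq 0} 4^{-q} \leq e^2.$$
By Jensen's inequality, $\E Z \leq 2$.
\end{proof}

We shall produce records by random sampling,
as in Maurey's empirical method~\cite{Pisier}.
The following claim shows that little is lost in the sampling.

\begin{claim}
\label{clm:poisson}
Let $w_1,\ldots,w_M \in [0,1]$,
and let $Q_1,\ldots,Q_M$ be independent Poisson variables.
Let $W = \sum_k w_k Q_k$ and $\mu = \E W$.
Then
$$\tfrac13 \min\{1,\mu\} \leq \E \min\{1,W\} \leq \min\{1,\mu\}.$$
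\end{claim}

\begin{proof}
The upper bound holds by concavity.
For the lower bound,
$$\E \min\{1,W\} \geq 1-\E e^{-W}
= 1 - \exp \Big( -\sum_k (1-e^{-w_k}) \E Q_k \Big) \geq 1-e^{-\mu/2},$$
and the right side is at least $\tfrac13 \min\{1,\mu\}$.
\end{proof}

\section{Finding an uncovered point}
\label{sec:main}

We now prove the theorem, with
$$A = 2 \cdot 10^6 \qquad \text{and} \qquad c = \frac{1}{24 A^4}.$$
Suppose that the sets $C_i$ cover $K$ although $\sum_i r_i \log^9(2/r_i) < c$.
We may discard empty sets.
Note that $r_i < \tfrac12$ for all $i$.

Give each set a level $j_i \geq 1$ with $r_i < 2^{-j_i}$.
If $r_i>0$, take the largest such integer.
If $r_i=0$, take $j_i$ so large that the terms $j_i^9 2^{-j_i}$
of all these sets add up to at most $c$.
Then
\begin{align}
\label{eqn:small}
\sum_i j_i^9 2^{-j_i} \leq 3c = \frac{1}{8A^4}.
\end{align}

Let $\nu_i$ be given by Lemma~\ref{lem:witness} for $C_i$ and $r = 2^{-j_i}$.
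Let $O_i$ be the set of points at which all witnesses in the support of $\nu_i$ are negative.
The sets $O_i$ are weakly open and they cover $K$.
Keep finitely many of them that still cover $K$.
By the lemma,
\begin{align}
\label{eqn:near}
\E_{\ell \sim \nu_i} |\ell(x)| \leq 2^{-j_i} \qquad \text{for all } x \in O_i \cap K.
\end{align}
Let $n_j$ be the number of kept sets of level $j$.
By~\eqref{eqn:small}, we have $n_j \leq 2^j$.

Each level has four parameters:
$$m_j = A^2 j^4, \qquad L_j = A^2 j^6, \qquad h_j = L_j 2^{-j}, \qquad p_j = j m_j 2^{-j}.$$
We call $p_j$ the {\em price} of level $j$.
By~\eqref{eqn:small}, if $n_j \geq 1$ then $p_j \leq \tfrac12$.

For each kept set $O_i$ of level $j$, prepare $\lfloor 2^j/m_j \rfloor$ batches,
each with $m_j$ independent samples from $\nu_i$.
This is a table in the sense of Section~\ref{sec:compress}.

The procedure starts at $x_0=0$.
It halts as soon as the current point is outside $K$,
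or the total price paid is at least $\tfrac12$.
Otherwise, step $t$ is performed as follows.
\begin{enumerate}
\item Let $i = i(t)$ be the least index with $x_{t-1} \in O_i$.
We say that the step {\em serves} $i$, and that its level is $j(t) = j_i$.
\item Let $b(t)$ be the first unused batch of $i$.
Draw fresh independent copies $\xi_u$ of $\xi$, and move to
$$x_t = x_{t-1} + 2^{-j(t)} \sum_{u \in b(t)} \xi_u v_u .$$
\item Pay $p_{j(t)}$.
\end{enumerate}
The total price $\Pi$ is at most one.
So a set of level $j$ is served at most $1/p_j \leq 2^j/m_j$ times,
and the batches never run out.
Let $T$ be the number of batches in the table.
After the procedure halts, let the point stay in place until time $T$.

\begin{claim}
\label{clm:price}
$\E \Pi \geq \tfrac14$.
\end{claim}

\begin{proof}
Let $\Sigma = \sum_t \sum_{u \in b(t)} \min\{1, 2^{-j(t)} |\xi_u|\}$.
If the procedure leaves $K$, then $\Sigma \geq 1$ by the triangle inequality.
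If it does not, then $\Pi \geq \tfrac12$.
In both cases, $\Sigma + 2\Pi \geq 1$.
Since $\Pr[|\xi|>w] \leq \tfrac{1}{w}$, we have
$\E \min\{1,2^{-j}|\xi|\} \leq 2j 2^{-j}$.
Therefore $\E \Sigma \leq 2 \E \Pi$.
\end{proof}

The rest of the proof shows that $\E \Pi < \tfrac14$.
Let $\F_{t-1}$ contain the first $t-1$ steps
and the witnesses of step $t$, but not the Cauchy variables of step $t$.
A combination $\sum_u a_u \xi_u$ is distributed as $(\sum_u |a_u|) \xi$.
So for every fixed witness $\ell$, the sequence $\ell(x_t)$ is a Cauchy walk with sizes
$$\gamma_t(\ell) = 2^{-j(t)} \sum_{u \in b(t)} |\ell'(v_u)| \leq p_{j(t)},$$
where $\gamma_t(\ell)=0$ after halting.
These sizes add up to at most one.

For a step $t$, let $t^+$ be the next step that serves the same set,
and let $t^+ = T+1$ if there is none.
The {\em exposure} of $\ell$ following step $t$ is
$$\phi_t(\ell) = \min \Big\{ 1, \frac{1}{h_{j(t)}} \sum_{t \leq s < t^+} \gamma_s(\ell) \Big\}.$$
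Fix a level $j$ with $n_j \geq 1$.
Let $N_j$ be the expected number of steps of level $j$.
We compare the exposure of the witnesses that were pushed,
$$D_j = \E \sum_{t : j(t)=j} \ \sum_{u \in b(t)} \phi_t(\ell_u),$$
with the exposure of typical witnesses,
$$H_j = \E \sum_{t : j(t)=j} \ \E_{\ell \sim \nu_{i(t)}} \phi_t(\ell).$$

The pushed witnesses must be exposed fairly often.

\begin{claim}
\label{clm:pushed}
$\displaystyle D_j \geq \frac{m_j N_j}{2500 \sqrt{L_j}} - m_j n_j$.
\end{claim}

\begin{proof}
Fix $t$, and condition on an outcome of the first $t-1$ steps
for which step $t$ takes place and has level $j$.
Fix a cell $u \in b(t)$, and write $\ell = \ell_u$ and $r = 2^{-j}$.
The cell has not been read yet, so $\ell \sim \nu_{i(t)}$.
By~\eqref{eqn:near}, with probability at least $\tfrac12$ we have $\ell(x_{t-1}) \geq -2r$.

Condition also on the whole batch, and suppose that this event holds.
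Because $\ell'(v_u)=1$, we have $\gamma_t(\ell) \geq r$.
So $\ell(x_t) \geq r$ with probability at least $\Pr[\xi \geq 3] > \tfrac{1}{10}$.

Suppose that this happens too.
Condition on $\F_t$ and apply Lemma~\ref{lem:positive}
to the walk $\ell(x_{t+s})/r$, with $L = L_j$.
With probability at least $1/(124\sqrt{L_j})$,
the witness $\ell$ stays positive for as long as the sizes after step $t$
add up to at most $h_j$.
If $t^+ \leq T$, then $x_{t^+-1} \in O_{i(t)}$, and $\ell$ is negative at that point.

Altogether, with probability at least $1/(2500\sqrt{L_j})$,
either $\phi_t(\ell_u)=1$ or $t^+ = T+1$.
Sum over $t$ and $u$, and note that each set has at most one step with $t^+=T+1$.
\end{proof}

Typical witnesses are rarely exposed, because there are only $j$ scales to go through.

\begin{claim}
\label{clm:typical}
$\displaystyle H_j \leq 9 j n_j + \frac{N_j}{L_j}$.
\end{claim}

\begin{proof}
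By~\eqref{eqn:near}, at each step $t$ of level $j$,
the witnesses with $|\ell(x_{t-1})| > h_j$ have $\nu_{i(t)}$-measure at most $1/L_j$.
They contribute at most $N_j/L_j$ to $H_j$.

For the others, fix a set $i$ of level $j$ and a witness $\ell$ in the support of $\nu_i$.
Let $\sigma_k+1$ be the $k$'th step that serves $i$,
and let $\sigma_k = T$ if there is no such step.
These are stopping times.
By Lemma~\ref{lem:scales},
$$\E \sum_{t : i(t)=i} 1_{|\ell(x_{t-1})| \leq h_j} \, \phi_t(\ell)
\leq 9 \ln (1+1/h_j) \leq 9j.$$
Average over $\ell \sim \nu_i$, and sum over the $n_j$ sets.
\end{proof}

The procedure cannot tell the two kinds of witnesses apart very well.

\begin{claim}
\label{clm:compare}
$\displaystyle D_j \leq 6 m_j H_j + \frac{15}{h_j} + 9 j N_j + 6$.
\end{claim}

\begin{proof}
Fix the table and the entire run. We build a random record for level $j$.
Go over all steps $s$, of all levels, in order.
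For each cell $u \in b(s)$, append to $g$ a Poisson number of copies of $u$,
with mean $2^{-j(s)}/h_j$, independently.
The expected length of $g$ is
$$\sum_s \frac{j(s) m_{j(s)} 2^{-j(s)}}{h_j} = \frac{\Pi}{h_j} \leq \frac{1}{h_j}.$$
Let $S$ be the set of batches $b(t)$ of level $j$.
Let $I_{b(t)}$ be the interval of positions in $g$
that were filled during the steps $t \leq s < t^+$.

By Claim~\ref{clm:poisson}, for every witness $\ell$,
the expectation of $\psi_{b(t)}(\ell)$ over the Poisson variables
lies between $\tfrac13 \phi_t(\ell)$ and $\phi_t(\ell)$.
Lemma~\ref{lem:compress} holds for all records simultaneously,
so we may average it over ours:
$$\frac13 \sum_{t : j(t)=j} \ \sum_{u \in b(t)} \phi_t(\ell_u)
\leq 2 m_j \sum_{t : j(t)=j} \ \E_{\ell \sim \nu_{i(t)}} \phi_t(\ell)
+ \frac{5}{h_j} + 3j|S| + Z.$$
Now take the expectation over the table and the run,
and use $\E |S| = N_j$ and $\E Z \leq 2$.
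\end{proof}

It remains to combine the estimates.
Our parameters satisfy $m_j/\sqrt{L_j} = Aj$ and $m_j/L_j = 1/j^2$.
Claims~\ref{clm:pushed}, \ref{clm:typical} and~\ref{clm:compare} give
$$800 j N_j \leq m_j n_j + 54 j m_j n_j + \frac{6 N_j}{j^2} + \frac{15}{h_j} + 9 j N_j + 6.$$
Since $n_j \geq 1$, it follows that
$$400 j N_j \leq 61 j m_j n_j + \frac{15 \cdot 2^j}{L_j}.$$
Multiply by $m_j 2^{-j}/400$ to get
$$p_j N_j \leq A^4 j^9 2^{-j} n_j + \frac{3}{80 j^2}.$$
Sum over all levels with $n_j \geq 1$. By~\eqref{eqn:small},$$\E \Pi = \sum_j p_j N_j \leq \frac18 + \frac{3}{80} \cdot \frac{\pi^2}{6} < \frac14.$$
This contradicts Claim~\ref{clm:price}, and the theorem is proved.

In summary, a covering would keep the procedure running
until it has paid a constant price on average.
To bring the point back into a set, later steps must disturb
a $1/\sqrt{L_j}$ fraction of the witnesses that were pushed, up to a constant factor.
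By compression, this requires disturbing typical witnesses as well.
Each such disturbance uses up a scale,
and a set of inradius $r$ has only about $\log(1/r)$ scales to offer.

\end{document}
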